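\documentclass{amsproc}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newcommand{\BA}{\mathbb{A}} \newcommand{\BQ}{\mathbb{Q}} \newcommand{\BR}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}} \newcommand{\SL}{\mathrm{SL}}
\newcommand{\RN}{\mathrm{N}} \newcommand{\Tr}{\mathrm{Tr}\,} \newcommand{\nd}{\mathrm{d}}
\newcommand{\diag}{\mathrm{diag}} \newcommand{\Ad}{\mathrm{Ad}} \newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Critical Zeros over Quadratic Fields]{Counting Critical Zeros of $L$-functions for $\GL_2$ over Quadratic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a unitary cuspidal representation of $\GL_2$ over a real or imaginary quadratic field, so that $L(s,\pi)$ has degree four. We prove that $L(s,\pi)$ has $\gg T^{1/4-\eps}$ zeros of odd order on the critical line up to height $T$, and that the gaps between them are $O(T^{9/10+\eps})$. If the norm of the conductor of $\pi$ is a square, the exponents improve to $1/2$ and $2/3$. The results are unconditional and apply to every elliptic curve over a real quadratic field. The proof rests on Hecke's integral and on a sharp sixth moment bound for horocycle integrals, which we deduce from decoupling for the parabola.
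\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

One of the oldest questions about an $L$-function is how many of its zeros can be shown to lie on the critical line. In this paper, we prove lower bounds of power type for this number in the case of cusp forms on $\GL_2$ over a quadratic field $F$, that is, for Hilbert and Bianchi forms. Their $L$-functions have degree four over $\BQ$, and in general they do not factor.

For the Riemann zeta function, Hardy \cite{Har} found infinitely many critical zeros. Hardy and Littlewood showed that the gaps between them are $O(T^{1/4+\eps})$ \cite{HL1} and that there are $\gg T$ of them up to height $T$ \cite{HL2}, and Selberg \cite{Sel} obtained a positive proportion. All of these results have analogues in degree two; see \cite{Wil,PT,EHS,Haf1,Haf2,Jut}. In degree three there are results on average over twists \cite{CIS}. For an individual primitive $L$-function of degree greater than two, we know of no published lower bound of power type.

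The classical method compares the integrals of Hardy's function $Z(t)$ and of $|Z(t)|$ over short intervals. In degree four it meets two difficulties.
\begin{itemize}
\item[(1)] A smooth integral of $Z(t)$ over $[T,2T]$ is essentially $T^{-1/2}$ times a sum of $T^2$ coefficients against a phase $e(c\sqrt n)$. Wilton's argument, which uses the boundedness of the cusp form, gives only $O(T)$ for the integral. This says nothing about intervals of length $T^{1-\delta}$.
\item[(2)] The argument of \cite{HL2} needs a sharp second moment, which is not available. In degree four it would be as strong as the eighth moment of $\zeta(s)$.
\end{itemize}

By Hecke's integral, with a test vector as in \cite{Sar,MV}, the Fourier transform of $Z(t)$ near the origin is an average of a cusp form over expanding conics close to $x\bar x=\alpha$. Here $\alpha$ is a rational multiple of $\sqrt q$, and $q$ is the norm of the conductor. Each conic lies on an orbit of $\SL_2(\BR)$ in a quotient of $\SL_2(F\otimes\BR)$. Such averages are the subject of the theorems of Ratner \cite{Rat} and Shah \cite{Sha}, which Lindenstrauss, Mohammadi and Wang \cite{LMW} made effective with an unspecified exponent. We estimate them directly, by
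\begin{itemize}
\item[(1)] proving square-root cancellation in $L^6$ for horocycle integrals, through repeated use of the decoupling theorem of Bourgain and Demeter \cite{BD}, and
\item[(2)] showing that, for irrational $\alpha$, thin neighborhoods of the conics overlap only boundedly in the quotient.
\end{itemize}
These two steps play the roles of the two spacing problems of Bombieri and Iwaniec \cite{BI}; compare also Jutila's sixth moment in \cite{Jut}. For rational $\alpha$ the orbit is closed and (2) fails. We then use an $L^2$ argument on the closed orbit, in the spirit of \cite{BR}.

\subsection*{Statement of Results}

Let $F$ be a real or imaginary quadratic field. Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\BA_F)$ with unitary central character, and let $q$ be the norm of its conductor. There is no restriction on the class number, the level, or the Archimedean type. Let $N_0(T,\pi)$ be the number of $t\in[T,2T]$ such that $\frac12+it$ is a zero of odd order of $L(s,\pi)$.

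\begin{thm}\label{thm: count}
For any $\eps>0$ and all sufficiently large $T$, we have
\[
N_0(T,\pi)\gg T^{1/4-\eps}.
\]
If $q$ is a square, in particular if $\pi$ has level one, then
\[
N_0(T,\pi)\gg T^{1/2-\eps}.
\]
\end{thm}

\begin{thm}\label{thm: gap}
For any $\eps>0$ and all sufficiently large $T$, there is a zero $\frac12+it$ of odd order of $L(s,\pi)$ with $|t-T|\leqslant T^{9/10+\eps}$. If $q$ is a square, then $9/10$ may be replaced by $2/3$.
\end{thm}

The exponents $1/2$ and $2/3$ are those familiar from the error terms in the second moment of a $\GL_2$ $L$-function over $\BQ$ and in the fourth moment of $\zeta(s)$; see \cite{Goo,IM}.

If $\pi$ is not isomorphic to its Galois conjugate, then $L(s,\pi)$ is the $L$-function of a cuspidal representation of $\GL_4(\BA_\BQ)$ by \cite{AC}. Elliptic curves over real quadratic fields are modular by \cite{FLS}, so we obtain the following consequence.

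\begin{cor}
The Hasse--Weil $L$-function of any elliptic curve over a real quadratic field has $\gg T^{1/4-\eps}$ zeros $1+it$ of odd order with $T\leqslant t\leqslant 2T$, for all large $T$.
\end{cor}

\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$. The letters $\eps$ and $A$ denote arbitrarily small and arbitrarily large positive constants. Implied constants may depend on $F$, $\pi$, $\eps$, $A$, and on lattices and test functions that have been fixed. The parameter $T$ is always large.

\part{Preliminaries}

\section{Fields and Groups}

Let $\mathcal O$ be the ring of integers of $F$ and $d_F$ its discriminant. To treat both signatures at once, write
\[
F_\infty=F\otimes\BR=\BR\oplus\BR j,\qquad j^2=\mathrm{sgn}(d_F).
\]
For $x=s+jt$ put $\bar x=s-jt$, $\RN x=x\bar x$, $\Tr x=2s$ and $\Im x=t$, and let $|x|$ be the Euclidean norm. The ring $\mathcal O$ is discrete in $F_\infty$.

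Let $G=\SL_2(F_\infty)$ and $H=\SL_2(\BR)$, with Lie algebras $\mathfrak g=\mathfrak h\oplus j\mathfrak h$ and $\mathfrak h$. Define
\[
E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\Xi=\begin{pmatrix}0&1\\ j^2&0\end{pmatrix},\qquad
C=\begin{pmatrix}j&1\\-j&1\end{pmatrix}.
\]
Let $n(x)=\exp(xE)$ and let $n^-(x)$ be its transpose. Put $d(y)=\diag(y,1)$, and $a(y)=\diag(y^{1/2},y^{-1/2})$ for $y>0$. For $\zeta\in F_\infty$ let
\[
h(\zeta)=\exp(\zeta\Xi)=\begin{pmatrix}\cosh j\zeta&j^{-1}\sinh j\zeta\\ j\sinh j\zeta&\cosh j\zeta\end{pmatrix}.
\]
This lies in $H$ when $\zeta$ is real. Direct calculation gives
\begin{gather}
a(y)n(x)=n(xy)a(y),\qquad a(y)n^-(x)=n^-(x/y)a(y),\\
Ch(\zeta)C^{-1}=\diag(e^{j\zeta},e^{-j\zeta}),\qquad n(1)d(2j)=Cn^-(j).\label{eq: Cayley}
\end{gather}
The map $x\mapsto\bar x$ interchanges the rows of $C$. Hence $CHC^{-1}$ consists of the matrices $\left(\begin{smallmatrix}p&\bar r\\ r&\bar p\end{smallmatrix}\right)$ in $G$, and it is the special unitary group of the form $\RN x_1-\RN x_2$.

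\section{\texorpdfstring{Automorphic $L$-functions}{Automorphic L-functions}}

\subsection{Hardy's Function}
Write
\[
L(s,\pi)=\sum_{\mathfrak n}\frac{\lambda(\mathfrak n)}{(\RN\mathfrak n)^{s}}=\sum_{n\geqslant1}\frac{\nu(n)}{n^s}.
\]
This function is entire and grows polynomially in vertical strips. It has a gamma factor
\[
\gamma(s)=(d_F^2q)^{s/2}\pi^{-2s}\prod_{l=1}^4\Gamma\Big(\frac{s+\mu_l}2\Big),
\]
and by the functional equation \cite{JL} there is a constant $\kappa$ of modulus one such that
\[
Z(t)=\kappa\,\frac{\gamma(\frac12+it)}{|\gamma(\frac12+it)|}\,L\big(\tfrac12+it,\pi\big)
\]
is real for real $t$. The sign changes of $Z(t)$ are the critical zeros of odd order.

We call a function $\Theta(t)$ on $[T,2T]$ \emph{flat} if $\Theta^{(l)}(t)\ll_l T^{-l}$ for all $l\geqslant0$. By Stirling's formula,
\begin{equation}\label{eq: Stirling}
Z(t)=\Theta_1(t)\,(|d_F|\sqrt q)^{it}\Big(\frac t{2\pi e}\Big)^{2it}L\big(\tfrac12+it,\pi\big)
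\end{equation}
on $[T,2T]$, with $\Theta_1$ flat.

\subsection{A Lower Bound on Short Intervals}
Let $\mathcal G_M(t)=e^{-t^2/M^2}/(M\sqrt\pi)$. The next lemma refines the usual lower bound in Hardy's method by means of finitely many Euler factors.

\begin{lem}\label{lem: lower}
For every $B>0$ there is $M_0$ such that
\[
\int|Z(t)|\,\mathcal G_M(t-t_0)\,\nd t\geqslant B
\]
for all $M\geqslant M_0$ and all real $t_0$.
\end{lem}

\begin{proof}
Let $m$ be a positive rational number. Shifting the contour into the region of absolute convergence and integrating termwise, we find
\[
\int L\big(\tfrac12+it,\pi\big)m^{it}\mathcal G_M(t-t_0)\,\nd t=\sum_n\frac{\nu(n)}{\sqrt n}\Big(\frac mn\Big)^{it_0}e^{-M^2\log^2(m/n)/4}.
\]
As $M\to\infty$ this tends to $\nu(m)/\sqrt m$ uniformly in $t_0$, where $\nu(m)=0$ if $m$ is not an integer.

Let $\mathcal P$ be a finite set of split primes not dividing $q$. On the torus $\{|z_p|=1,\ p\in\mathcal P\}$ consider
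\[
f(z)=\prod_{p\in\mathcal P}f_p(z_p),\qquad f_p(z)=\sum_{l\geqslant0}\nu(p^l)p^{-l/2}z^l.
\]
Choose a trigonometric polynomial $g$ with $|g|\leqslant1$ and $|\int f\bar g|\geqslant\frac12\|f\|_1$. The conjugate of $g((p^{-it})_p)$ is a finite linear combination of functions $m^{it}$. Testing against it shows that the integral in the lemma is at least $\frac12\|f\|_1-o(1)$.

The Satake parameters at $\mathfrak p$ are at most $(\RN\mathfrak p)^{7/64}$ by \cite{BB}. So $f_p$ is holomorphic and zero-free on the closed unit disc, and
\[
\|f_p\|_1=\|f_p^{1/2}\|_2^2\geqslant1+|\nu(p)|^2/4p.
\]
It remains to see that $\sum|\nu(p)|^2/p$ diverges over the split primes. For these, $\nu(p)=\lambda(\mathfrak p)+\lambda(\bar{\mathfrak p})$. Let $\pi'$ be the Galois conjugate of $\pi$. As $s\to1^+$, the same bound for the Satake parameters gives
\[
\sum_{p\text{ split}}\frac{|\nu(p)|^2}{p^s}=\log L(s,\pi\times\tilde\pi)+\log|L(s,\pi\times\tilde\pi')|+O(1).
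\]
The first $L$-function has a pole at $s=1$ by \cite{JS}, and the second does not vanish there by \cite{Shd}.
\end{proof}

\subsection{Hecke's Integral}\label{sec: Hecke}
We use the standard additive character of $\BA_F/F$, whose Archimedean component is $e(-\Tr x)$. Fix $V\in C_c^\infty(F_\infty^\times)$, supported where $\RN y>0$ and $\Tr y>0$, and equal to $1$ near the real segment $[1/2\pi,1/\pi]$. The Kirillov model of $\pi_\infty$ contains $C_c^\infty(F_\infty^\times)$ by \cite{JS}. Hence there is a smooth cusp form $\phi\in\pi$ which is the new vector at every finite place and whose Archimedean Whittaker function satisfies $W(d(2jy))=V(y)$.

The form $\phi$ and all its derivatives are bounded, and $\phi$ is right invariant under $d(\widehat{\mathcal O}^\times)$. The element $n(jt)$ multiplies $V(y)$ by $e(-2j^2t\,\Tr y)$. Therefore the Fourier transform of $t\mapsto\phi(gn(jt))$ is supported in a compact interval that does not contain $0$ and does not depend on $g$.

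Put $g_T=n(1)d(2j)a(1/T)$. Unfolding as in \cite{JL}, we see that
\[
I(t)=\int_{F^\times\backslash\BA_F^\times}\phi(d(y)g_T)\,|y|_\BA^{it}\,\nd^\times y
\]
is equal to
\[
\kappa_T\,|d_F|^{it}L\big(\tfrac12+it,\pi\big)\int_{F_\infty^\times}V(y/T)\,e(-\Tr y)\,(\RN y)^{it}\,\nd^\times y,
\]
where $|\kappa_T|$ is a positive constant. After the substitution $y\to ty/2\pi$ the phase is $t(\log\RN y-\Tr y)$. Its only stationary point is $y=1$, and this point is non-degenerate. Stationary phase in two real variables evaluates the last integral on $[T,2T]$ as $T^{-1}(t/2\pi e)^{2it}\Theta_2(t)$, with $\Theta_2$ flat and $|\Theta_2|\asymp1$. Comparing with \eqref{eq: Stirling}, we obtain the exact identity
\begin{equation}\label{eq: Z = I}
Z(t)=T\,\Theta_3(t)\,q^{it/2}I(t),\qquad T\leqslant t\leqslant2T,
\end{equation}
with $\Theta_3$ flat.

\part{Analysis of Horocycle Integrals}

In this part $\Lambda$ is any lattice in $G$, and $X=\Lambda\backslash G$ carries its invariant probability measure. Lie algebra elements act by differentiation on the right.

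\section{Basic Properties}

\begin{defn}[Space of test functions]
Let $\mathscr V$ be the set of smooth functions $\varphi$ on $X$ that are bounded together with all their derivatives and have the following property. There is a compact interval $\Sigma\not\ni0$ which, for every $g$, supports the Fourier transform of $t\mapsto\varphi(gn(jt))$.
\end{defn}

The operator $\Ad(n(jt))$ is a quadratic polynomial in $t$. It follows that differentiation, and convolution along $n(jt)$ with a Schwartz function, preserve $\mathscr V$ and the interval $\Sigma$. A suitable such convolution inverts the derivative $jE$. Right translation by $a(y)$ also preserves $\mathscr V$, and it dilates $\Sigma$.

For $\varphi\in\mathscr V$, $w\in C_c^\infty(\BR)$, $U\geqslant1$ and real $|k|\leqslant2U$, define the horocycle integral
\begin{equation}
\mathcal A_k(g)=\mathcal A_k(g;w,\varphi)=\int w(s)\,\varphi\big(g\,n(s+jk/U)\,a(1/U)\big)\,\nd s.
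\end{equation}
Our estimates depend on $w$ and $\varphi$ only through the support of $w$, the interval $\Sigma$, and bounds for finitely many derivatives.

\begin{lem}\label{lem: derivatives}
Fix $D\in\mathfrak h$. Both $D\mathcal A_k$ and $U^{-1}(jD)\mathcal A_k$ are finite linear combinations of integrals $\mathcal A_k(\,\cdot\,;w',\varphi')$, with $w'$ and $\varphi'$ independent of $k$ and $U$. The coefficients are $O(1+|k|)$ in the first case and $O(1)$ in the second.
\end{lem}

\begin{proof}
For $x\in F_\infty$ we have
\begin{equation}\label{eq: Ad}
\Ad\big(n(x)a(1/U)\big)^{-1}D=\begin{pmatrix}p'(x)/2&Up(x)\\-p''(x)/2U&-p'(x)/2\end{pmatrix},
\end{equation}
where $D\mapsto p$ is a linear bijection from $\mathfrak h$ to the real polynomials of degree at most $2$. Take $x=s+jk/U$. The assertion for $U^{-1}jD$ is immediate. For $D$, write
\[
Up(x)=Up(s)+jkp'(s)+j^2k^2p''/2U.
\]
The operator $UE$ acts on the integrand as $\partial/\partial s$, so the first term may be integrated by parts.
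\end{proof}

\section{The Sixth Moment}

We recall the decoupling theorem for the parabola \cite{BD}. Divide $[0,1]$ into $P$ equal intervals $I$. If $\widehat f_I$ is supported within $O(P^{-2})$ of the arc $\{(s,s^2):s\in I\}$, then
\begin{equation}\label{eq: BD}
\Big\|\sum_If_I\Big\|_{L^6(\BR^2)}^6\ll P^{\eps}\Big(\sum_I\|f_I\|_6^2\Big)^3\leqslant P^{2+\eps}\sum_I\|f_I\|_6^6.
\end{equation}

\begin{prop}\label{prop: sixth}
We have $\|\mathcal A_0\|_{L^6(X)}\ll U^{-1/2+\eps}$.
\end{prop}

\begin{proof}
Let $P\geqslant2$ be an integer with $P\asymp U^\eps$. We first narrow the range of frequencies, a simple form of the device in \cite{PS}. Convolution along $n(jt)$ splits $\varphi$ into $O(P^2)$ functions $\varphi_0$, each with frequencies in an interval $\eta\cdot[1-P^{-2},1+P^{-2}]$ with $|\eta|\asymp1$. Each $\varphi_0$ is $O(1)$ and has first derivatives $O(P^4)$. Fix one of them, and for $N\ll U$ put
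\[
F_I(g)=\int_I\varphi_0(gn(s)a(1/N))\,\nd s,\qquad \Delta(N)=\|F_{[0,1]}\|_{L^6(X)}.
\]
For $I=[s_0,s_0+l]$ we have
\[
n(s_0+ls)a(1/N)=n(s_0)a(l)\,n(s)a(1/lN).
\]
By invariance of the measure,
\begin{equation}\label{eq: rescale}
\|F_I\|_{L^6(X)}=l\,\Delta(lN).
\end{equation}

For $y\in\BR^2$ let $D_y\in\mathfrak h$ correspond in \eqref{eq: Ad} to $p_y(s)=(y_1s+y_2s^2)/\eta$, and put $g_y=\exp(jD_y/N)$. Suppose that $N\geqslant P^{10}$, $|y|\leqslant P^3$ and $0\leqslant s\leqslant1$. Then
\begin{align*}
g_y\,n(s)a(1/N)&=n(s)a(1/N)\exp\big(p_y(s)jE+O(P^3/N)\big)\\
&=n(s)a(1/N)\,n(jp_y(s))\big(1+O(P^9/N)\big),
\end{align*}
where the second step uses $\Ad(n(jt))\ll1+t^2$. For each of the $P$ intervals $I$ it follows that
\begin{equation}\label{eq: F = G}
F_I(gg_y)=G_I(g,y)+O(P^{12}/N),
\end{equation}
where
\[
G_I(g,y)=\int_I\varphi_0\big(gn(s)a(1/N)n(jp_y(s))\big)\,\nd s.
\]
As a function of $y\in\BR^2$, $G_I(g,y)$ is bounded, and its Fourier transform is supported in $\{\tau(s,s^2):s\in I,\ |\tau-1|\leqslant P^{-2}\}$.

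Let $\beta$ be a Schwartz function with compact Fourier support and $|\beta|\geqslant1$ on the unit disc. Apply \eqref{eq: BD} to $\beta(y/P^2)G_I(g,y)$. On the left keep only $|y|\leqslant P^2$. On the right the range $|y|>P^3$ contributes $O(U^{-A})$. Now insert \eqref{eq: F = G} on both sides and integrate over $g\in X$. The translation by $g_y$ disappears, and \eqref{eq: rescale} gives
\[
\Delta(N)^6\ll P^\eps\big(P^{-3}\Delta(N/P)^6+P^{78}N^{-6}\big).
\]
Hence
\[
N^{1/2}\Delta(N)\ll P^\eps\big((N/P)^{1/2}\Delta(N/P)+P^{13}\big).
\]
After $O(1/\eps)$ iterations we reach $N<P^{10}$, where we use $\Delta(N)\ll1$. Thus $\Delta(N)\ll N^{-1/2}U^\eps P^{13}$.

By \eqref{eq: rescale} with $N=U$, every $F_I$ with $|I|\ll1$ has norm $O(U^{-1/2+\eps}P^{13})$. We insert the weight $w$ by partial integration, sum over the functions $\varphi_0$, and rename $\eps$.
\end{proof}

Define a thin neighborhood of the identity by
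\[
\mathcal B=\big\{\exp(D+jD'/U):\ D,D'\in\mathfrak h,\ \|D\|,\|D'\|\leqslant1/10\big\}.
\]
It is symmetric and has Haar measure $\asymp U^{-3}$.

\begin{cor}\label{cor: maximal}
The function $\mathcal A^*(g)=\sup_{b\in\mathcal B}|\mathcal A_0(gb)|$ satisfies
\[
\int_X\mathcal A^*(g)^6\,\nd g\ll U^{-3+\eps}.
\]
\end{cor}

\begin{proof}
Let $D_l$ be a basis of $\mathfrak h$. The basis $D_l$, $jD_l/U$ of $\mathfrak g$ has bounded structure constants. So derivatives in the coordinates $(D,D')$ on $\mathcal B$ are bounded combinations of derivatives along this basis. Apply Sobolev's inequality in these coordinates, integrate over $g$, and use Lemma \ref{lem: derivatives} and Proposition \ref{prop: sixth}.
\end{proof}

\section{The Second Moment on a Closed Orbit}

In this section we assume that $\Lambda\cap H$ is a lattice in $H$. We give $Y=(\Lambda\cap H)\backslash H\subset X$ its invariant probability measure.

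\begin{lem}\label{lem: correlation}
For $\varphi\in\mathscr V$ and real $k$, $s$ with $1/2\leqslant|k|\leqslant|s|$, we have
\[
\int_Y\varphi(yn(jk))\,\overline{\varphi(yn(s+jk))}\,\nd y\ll\Big(\frac1{|k|}+\Big|\frac ks\Big|\Big)^A.
\]
\end{lem}

\begin{proof}
For a function $\Phi$ on $X\times X$ put
\[
\ell(\Phi)=\int_Y\Phi(yn(jk),yn(s+jk))\,\nd y.
\]
Let $D\in\mathfrak h$ correspond to $p(x)=x(s-x)/s$. By \eqref{eq: Ad} with $U=1$,
\begin{align*}
\Ad(n(jk))^{-1}D&=kjE+O(1+k^2/|s|),\\
\Ad(n(s+jk))^{-1}D&=-kjE+O(1+k^2/|s|).
\end{align*}
Put $E^*=(jE,-jE)$. Since $\nd y$ is invariant under the flow of $D$, we have $\ell(E^*\Phi)=\ell(D^*\Phi)$ for some $D^*\in\mathfrak g\times\mathfrak g$ of norm $O(1/|k|+|k/s|)$.

The frequencies of $\Phi=\varphi\otimes\bar\varphi$ along the flow of $E^*$ lie in $\Sigma+\Sigma$, which does not contain $0$. As in the case of $\mathscr V$, this property is preserved by differentiation, and $E^*$ is inverted on such functions by a fixed Schwartz convolution. So we may iterate the identity $\ell(\Phi)=\ell(D^*(E^*)^{-1}\Phi)$.
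\end{proof}

\begin{lem}\label{lem: short}
For $K\geqslant1$ we have
\[
\int_{1/2\leqslant|t|\leqslant2}\int_Y\Big|\int w(s)\,\varphi\big(yn(s+jt)a(1/K)\big)\,\nd s\Big|^2\nd y\,\nd t\ll\frac1K.
\]
\end{lem}

\begin{proof}
Replace $y$ by $yn^-(r)$ and average over $r$ in a small fixed interval about $0$. Denote the inner integral by $f(r,t)$. It suffices to prove $\iint|f|^2\,\nd r\,\nd t\ll1/K$ uniformly in $y$.

Let $\chi\in C_c^\infty(\BR^\times)$ be equal to $1$ for $1/4\leqslant|t|\leqslant4$, and let $\psi\in C_c^\infty(\BR^\times)$ be equal to $1$ near $\Sigma$. The function $f(r,\cdot)$ is bounded and has frequencies in $K\Sigma$. On $1/2\leqslant|t|\leqslant2$ it therefore agrees, up to $O(K^{-A})$, with the Fourier multiplier $\psi(\cdot/K)$ applied to $\chi f$. By Plancherel's formula it is enough to show that
\begin{equation}\label{eq: Hormander}
\iint|\psi(\eta)|^2\Big|\int\chi(t)f(r,t)e(-K\eta t)\,\nd t\Big|^2\nd r\,\nd\eta\ll K^{-2}.
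\end{equation}

With $x=s+jt$ and $\xi=x/(1+rx)$, we have
\[
n^-(r)n(x)a(1/K)=n(\xi)a(1/K)\begin{pmatrix}1-r\xi&0\\ r/K&(1-r\xi)^{-1}\end{pmatrix}.
\]
So the inner integral in \eqref{eq: Hormander} takes the form
\[
\int_{F_\infty}e\Big(-K\eta\,\Im\frac{\xi}{1-r\xi}\Big)f_1(\xi,r)\,\nd\xi.
\]
Here $f_1$ and its $r$-derivatives are uniformly bounded, and $\xi$ is confined to a fixed compact set on which $\Im\xi\neq0$. After a smooth cutoff and a Fourier expansion in $r$, we may assume that $f_1$ does not depend on $r$.

At $r=0$, the mixed Hessian of $\eta\,\Im(\xi/(1-r\xi))$ in $\xi$ and $(\eta,r)$ has determinant $\pm2\eta\,\Im\xi$. It is therefore non-degenerate for small $r$. By H\"ormander's theorem \cite{Hor}, an oscillatory integral operator on $L^2(\BR^2)$ with frequency $K$, smooth compactly supported amplitude and non-degenerate mixed Hessian has norm $O(1/K)$. This proves \eqref{eq: Hormander}.
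\end{proof}

\begin{prop}\label{prop: second}
For $1\leqslant K\leqslant U$ we have
\[
\int_{K/2\leqslant|k|\leqslant2K}\int_Y|\mathcal A_k(y)|^2\,\nd y\,\nd k\ll\frac{K^{1+\eps}}U+K^{-A}.
\]
\end{prop}

\begin{proof}
Write
\[
\mathcal A_k(ya(U))=\frac1U\int w(s/U)\,\varphi(yn(s+jk))\,\nd s,
\]
and split the integral smoothly into $O(U/K)$ pieces of length $O(K)$. By Lemma \ref{lem: short} and the $H$-invariance of $\nd y$, the square of each piece has integral $O(K^2/U^2)$ over $k$ and $y$. By Lemma \ref{lem: correlation}, the pairs of pieces at distance greater than $2K^{1+\eps}$ contribute $O(K^{-A})$ in total. There remain $O(K^\eps U/K)$ pairs, and to these we apply the Cauchy--Schwarz inequality.
\end{proof}

\part{Sign Changes of Hardy's Function}

\section{Setup: Application of Hecke's Integral}

\subsection{Reduction to Integrals over Conics}
For real $k$, let $\mathscr P(k)$ be the average of $\phi(d(y)g_T)$ over the idele classes with $|y|_\BA=q^{-1/2}e^{4k/T}$. This function is integrable, and it is $O(1)$ uniformly in $T$. Fix $\chi_0\in C_c^\infty(1,2)$ equal to $1$ on $[1.1,1.9]$. Then \eqref{eq: Z = I} becomes
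\begin{equation}\label{eq: Z = P}
\chi_0(t/T)Z(t)=\Theta(t)\int\mathscr P(k)e^{4ikt/T}\,\nd k,
\end{equation}
with $\Theta$ flat and supported in $[T,2T]$.

The norm-one idele classes modulo $\widehat{\mathcal O}^\times$ form a compact Lie group of dimension one, with local parameter $e^{2j\theta}$, $\theta\in\BR$. A partition of unity thus reduces $\mathscr P(k)$ to finitely many integrals over
\[
y=y_0e^{2j\theta+2k/T},\qquad|\theta|\leqslant1/10,
\]
where $y_0$ is a fixed idele of norm $q^{-1/2}$. Let $x_0$ be its Archimedean component, and put
\[
\alpha=\RN x_0\in\BQ^\times\sqrt q,\qquad g_0=d(x_0)C,\qquad\varphi(g)=\phi(d(y_0)Cg).
\]
The function $\varphi$ on $G$ is left invariant under $\Lambda=g_0^{-1}\Gamma g_0$ for some congruence subgroup $\Gamma\subset\SL_2(\mathcal O)$. It belongs to $\mathscr V$ by \S\ref{sec: Hecke}.

By \eqref{eq: Cayley} we have $g_T=Ca(1/T)n^-(j/T)$ and $d(e^{2j\zeta})C=e^{j\zeta}Ch(\zeta)$. The scalar $e^{j\zeta}$ acts through the unitary central character. Consequently $|\mathscr P(k)|$ is at most $O(1/T)$ plus a finite sum of terms $|J(\pm k)|$, where
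\begin{equation}
J(k)=\int v(\theta)\,\varphi\big(h(\theta+jk/T)\,a(1/T)\big)\,\nd\theta
\end{equation}
and $v$ is a fixed smooth function supported in $|\theta|\leqslant1/10$.

\begin{prop}\label{prop: main}
Let $(\vartheta_1,\vartheta_2)=(1/3,1/2)$ if $q$ is a square, and $(\vartheta_1,\vartheta_2)=(1/10,1/4)$ otherwise. For $l=1$ or $2$ and $R=T^{\vartheta_l-\eps}$, we have
\[
\int_{-R}^R|J(k)|^l\,\nd k\ll1.
\]
\end{prop}

We prove this in \S\ref{sec: irrational} and \S\ref{sec: rational}.

\subsection{Proof of Theorems \ref{thm: count} and \ref{thm: gap}}
Let $R$ be as in Proposition \ref{prop: main}, let $M=T^{1+\eps}/R$, and let $t_0\in[5T/4,7T/4]$. Denote by $Z_0(t)$ the part of the right-hand side of \eqref{eq: Z = P} with $|k|\leqslant R$. Partial integration gives
\[
\int\Theta(t)\mathcal G_M(t-t_0)e^{4ikt/T}\,\nd t\ll(M|k|/T)^{-A}.
\]
Since $Z$ grows polynomially, it follows that
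\[
Z*\mathcal G_M(t_0)=Z_0*\mathcal G_M(t_0)+o(1).
\]
Fix a large constant $B$. If $Z$ has no sign change within $M\log T$ of $t_0$, then Lemma \ref{lem: lower} yields
\begin{equation}\label{eq: large}
|Z_0*\mathcal G_M(t_0)|\geqslant B-o(1).
\end{equation}

For $l=1$, Proposition \ref{prop: main} gives $Z_0(t)\ll1$, with a constant independent of $B$. So \eqref{eq: large} fails for every $t_0$ if $B$ is large enough. This proves Theorem \ref{thm: gap}.

For $l=2$, Proposition \ref{prop: main} and Plancherel's formula give
\[
\|Z_0*\mathcal G_M\|_2^2\leqslant\|Z_0\|_2^2\ll T.
\]
So \eqref{eq: large} holds only on a set of measure $O(T/B^2)$. For large $B$, a set of $t_0$ of measure at least $T/4$ lies within $M\log T$ of a sign change. Hence
\[
N_0(T,\pi)\gg\frac T{M\log T}\gg T^{\vartheta_2-3\eps},
\]
which proves Theorem \ref{thm: count}.

\subsection{Division into Short Arcs}
Fix a smooth $w$ supported in $|s|\leqslant1/10$ with $\int w=1$.

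\begin{lem}\label{lem: arcs}
Let $SU=T$ with $S,U\geqslant1$.

{\rm(1)} For every $k$ we have
\[
J(k)=\int v(\theta)\,\mathcal A_0\big(h(\theta+jk/T)a(1/S)\big)\,\nd\theta+O(1/S).
\]

{\rm(2)} For $|k|\leqslant2\min\{S,U\}$ we have
\[
J(k)=\int v(\theta)\,\mathcal A_k\big(h(\theta)a(1/S)\big)\,\nd\theta+O(1/S).
\]
\end{lem}

\begin{proof}
For small $\zeta$, the matrix $h(\zeta)$ is $n(\tau(\zeta))$ times a lower triangular matrix $1+O(|\zeta|)$, where $\tau(\zeta)=j^{-1}\tanh j\zeta$. Let $\theta_s\ll1/S$ be the real number with $\tau(\theta_s)=s/S$. Since $\tau'(\zeta)=1+O(|\zeta|^2)$, for $k$ as in (2) we have
\[
\tau(\theta_s+jk/T)=s/S+jk/T+O(1/ST),
\]
and therefore
\begin{equation}\label{eq: arc}
h(\theta_s+jk/T)\,a(1/T)=a(1/S)\,n(s+jk/U)\,a(1/U)\,(1+O(1/S)).
\end{equation}
In $J(k)$ replace $\theta$ by $\theta+\theta_s$, use $v(\theta+\theta_s)=v(\theta)+O(1/S)$, and integrate against $w(s)\,\nd s$. Then \eqref{eq: arc} gives (2), and its case $k=0$ gives (1).
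\end{proof}

\section{The Case of a Non-square Conductor}\label{sec: irrational}

In this section $\alpha$ is a quadratic irrational and $R\leqslant T^{1/4}$. Put $\alpha_k=\alpha e^{4j^2k/T}$. Let $c_0$ be a sufficiently large constant. We say that $k\in[-R,R]$ is \emph{$S$-good} if there is no reduced fraction $p/m$ with
\begin{equation}\label{eq: good}
1\leqslant m\leqslant c_0S,\qquad\Big|\alpha_k-\frac pm\Big|\leqslant\frac{c_0S^2}{Tm^2}.
\end{equation}
Let $S_1=c_1\sqrt T$, where $c_1>0$ is sufficiently small in terms of $c_0$.

\begin{lem}\label{lem: spacing}
Let $R\leqslant S\leqslant S_1$, and let $\mathcal K$ be the set of $S$-good $k$. Then
\[
\int_{\mathcal K}|J(k)|^6\,\nd k\ll T^\eps/S.
\]
\end{lem}

\begin{proof}
Put $U=T/S$ and $\sigma=S/U\leqslant c_1^2$. For $k\in\mathcal K$ and $|\theta|\leqslant1/10$ write $\zeta=\theta+jk/T$, and let $\Omega\subset G$ be the union of the sets $h(\zeta)a(1/S)\mathcal B$. We claim that only $O(1)$ elements $\delta\in\Lambda$ satisfy $\delta\Omega\cap\Omega\neq\emptyset$.

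Write $\delta=g_0^{-1}\gamma g_0$ with $\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{smallmatrix}\right)\in\SL_2(\mathcal O)$, and suppose that
\begin{equation}\label{eq: coincidence}
\delta\,h(\zeta)a(1/S)=h(\zeta')a(1/S)\,b,\qquad b\in\mathcal B\mathcal B.
\end{equation}
The element $b$ is within $O(1/U)$ of a bounded element of $H$. Hence the matrix
\[
Q=h(-jk'/T)\,\delta\,h(jk/T)=h(\theta')a(1/S)\,b\,a(S)h(-\theta)
\]
satisfies
\begin{equation}\label{eq: Q}
Q\ll S,\qquad Q-\bar Q\ll\sigma,\qquad Q\in H\cdot(1+O(\sigma)).
\end{equation}
With $u=j^2k/T$ and $u'=j^2k'/T$, formula \eqref{eq: Cayley} gives
\[
CQC^{-1}=\begin{pmatrix}\gamma_1e^{u-u'}&\gamma_2x_0^{-1}e^{-u-u'}\\ \gamma_3x_0e^{u+u'}&\gamma_4e^{u'-u}\end{pmatrix}.
\]
Note that $u,u'\ll R/T\leqslant\sigma/S$. The first two bounds in \eqref{eq: Q} now show that
\[
\gamma\ll S,\qquad\gamma_4-\bar\gamma_1\ll\sigma,\qquad\gamma_2-\alpha\bar\gamma_3\ll\sigma.
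\]
Since $\sigma$ is small and $\mathcal O$ is discrete, $\gamma_4=\bar\gamma_1$. Evaluating the form $\RN x_1-\RN x_2$ on the first column of $CQC^{-1}$, and using the third property in \eqref{eq: Q}, we get
\begin{equation}\label{eq: norm}
\RN\gamma_1-\alpha_{k'}\RN\gamma_3=1+O(\sigma).
\end{equation}

Suppose that $\gamma_3\neq0$, and write $(\RN\gamma_1-1)/\RN\gamma_3=p/m$ in lowest terms. From $\gamma_2\gamma_3=\RN\gamma_1-1$ we obtain $m\gamma_2=p\bar\gamma_3$. Thus $m$ divides $\gamma_3$ in $\mathcal O$, and $m^2\leqslant|\RN\gamma_3|\ll S^2$. By \eqref{eq: norm} we have $\alpha_{k'}-p/m\ll\sigma/m^2$. For large $c_0$ this contradicts the assumption that $k'$ is $S$-good.

So $\gamma_3=0$, and then $\gamma_2=0$. It follows that $\delta$ commutes with $\Xi$, and so does
\begin{equation}\label{eq: diagonal}
\delta\,h(\zeta-\zeta')=a(1/S)\,b\,a(S).
\end{equation}
This matrix has a bounded first row. A matrix commuting with $\Xi$ has the form $x_1+x_2\Xi$, where $(x_1,x_2)$ is its first row. Hence $\delta$ is bounded, and the claim follows.

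Next take $\delta=1$ in \eqref{eq: coincidence}. The upper right entry of \eqref{eq: diagonal} is $j^{-1}\sinh j(\zeta-\zeta')$. It is $O(1/S)$ and has imaginary part $O(1/T)$, so $\theta-\theta'\ll1/S$ and $k-k'\ll1$. Thus a given point of $G$ belongs to $h(\zeta)a(1/S)\mathcal B$ only for a set of $(k,\theta)$ of measure $O(1/S)$.

Finally, $|\mathcal A_0(g)|\leqslant\mathcal A^*(gb)$ for every $b\in\mathcal B$. Averaging over $b$, we find
\[
\int_{\mathcal K}\int|v(\theta)|\,\big|\mathcal A_0(h(\zeta)a(1/S))\big|^6\nd\theta\,\nd k\ll\frac{U^3}S\int_\Omega(\mathcal A^*)^6\ll\frac{U^3}S\int_X(\mathcal A^*)^6.
\]
The lemma follows from Corollary \ref{cor: maximal} and Lemma \ref{lem: arcs} (1).
\end{proof}

\begin{lem}\label{lem: bad}
Let $S\leqslant S_1$. The set of $k\in[-R,R]$ that are not $S$-good is empty unless $S\gg\sqrt{T/R}$, and it has measure $O(RS^2T^{-1}\log T)$.
\end{lem}

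\begin{proof}
By Liouville's inequality, $|\alpha-p/m|\gg m^{-2}$. Since $c_1$ is small, \eqref{eq: good} implies
\[
m^{-2}\ll|\alpha-p/m|\leqslant2|\alpha-\alpha_k|\ll R/T.
\]
This proves the first assertion. Reduced fractions with $m_0\leqslant m<2m_0$ are $\gg m_0^{-2}$ apart, so only $O(m_0^2R/T)$ of them can occur. Each excludes a set of $k$ of measure $O(S^2/m_0^2)$. We sum over dyadic $m_0$.
\end{proof}

We now prove Proposition \ref{prop: main} in this case. For $S=S_1,S_1/2,S_1/4,\dots$, let $\mathcal K_S$ be the set of $k$ for which $S$ is the largest of these numbers such that $k$ is $S$-good. By Lemma \ref{lem: bad}, these sets cover $[-R,R]$, they are empty unless $S\gg T^{3/8}$, and they have measure $O(RS^2T^{-1}\log T)$. (For $S=S_1$ the last bound is trivial.) By H\"older's inequality and Lemma \ref{lem: spacing},
\begin{align*}
\int_{-R}^R|J(k)|^2\,\nd k&\ll T^{\eps/2}\sum_S\Big(\frac{RS^2}T\Big)^{2/3}S^{-1/3}\ll R^{2/3}T^{-1/6+\eps/2},\\
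\int_{-R}^R|J(k)|\,\nd k&\ll T^{\eps/2}\sum_S\Big(\frac{RS^2}T\Big)^{5/6}S^{-1/6}\ll R^{5/6}T^{-1/12+\eps/2}.
\end{align*}
These bounds are $O(1)$ for $R=T^{1/4-\eps}$ and $R=T^{1/10-\eps}$ respectively.

\section{The Case of a Square Conductor}\label{sec: rational}

In this section $\alpha$ is rational. The group $g_0Hg_0^{-1}$ is the special unitary group of $\RN x_1-\alpha\RN x_2$, which is then defined over $\BQ$. By \cite{BHC}, $\Lambda\cap H$ is a lattice in $H$.

\begin{lem}\label{lem: rational}
For $1\leqslant K\leqslant T^{1/2-\eps}$ we have
\[
\int_{K\leqslant|k|\leqslant2K}|J(k)|^2\,\nd k\ll\frac{K^{2+2\eps}}T+K^{-1-2\eps}.
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{lem: arcs} (2) with $S=K^{1+\eps}$ and $U=T/S\geqslant K$. Its error term contributes $O(K^{-1-2\eps})$. To treat the main term we thicken the curve $h(\theta)a(1/S)$ in the two remaining directions of $H$.

By Lemma \ref{lem: derivatives}, the derivative of $r\mapsto\mathcal A_k(gn^-(r/S))$ is a combination of integrals of the same kind, with coefficients $O(K/S)=O(1)$. Moreover, for $1\leqslant\mu\leqslant2$ we have
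\[
\mathcal A_k(g;w,\varphi)=\mathcal A_{k/\mu}(ga(\mu);w_\mu,\varphi_\mu),
\]
where $w_\mu(s)=\mu w(\mu s)$ and $\varphi_\mu(g)=\varphi(ga(1/\mu))$. We apply the one-variable Sobolev inequality twice, first in $r$ and then in the parameter of the pair $(w_\mu,\varphi_\mu)$. For every $\mu\in[1,2]$ this gives
\[
|\mathcal A_k(g)|^2\ll\int_0^1\Psi_{k/\mu}\big(gn^-(r/S)a(\mu)\big)\,\nd r.
\]
Here $\Psi_k$ is an average of functions $|\mathcal A_k(\,\cdot\,;w',\varphi')|^2$ over a fixed family of pairs $(w',\varphi')$, to which Proposition \ref{prop: second} applies uniformly.

Take $g=h(\theta)a(1/S)$, so that
\[
gn^-(r/S)a(\mu)=h(\theta)n^-(r)a(\mu)\,a(1/S).
\]
The map $(\theta,r,\mu)\mapsto h(\theta)n^-(r)a(\mu)$ is a local diffeomorphism from a fixed compact box into $H$. The image of Lebesgue measure in $Y$ is therefore at most a constant times $\nd y$, and this remains true after translation by $a(1/S)$. Integrating over $\theta$, $\mu$ and $k$, and using Proposition \ref{prop: second}, we bound the contribution of the main term by
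\[
\int_{K/2\leqslant|k|\leqslant2K}\int_Y\Psi_k(y)\,\nd y\,\nd k\ll\frac{K^{1+\eps}}U+K^{-A}=\frac{K^{2+2\eps}}T+K^{-A}.\qedhere
\]
\end{proof}

The range $|k|\leqslant1$ contributes $O(1)$ to the integrals in Proposition \ref{prop: main}. Summing Lemma \ref{lem: rational} over dyadic $K\leqslant R$, and using the Cauchy--Schwarz inequality for $l=1$, we obtain
\[
\int_{-R}^R|J(k)|^2\,\nd k\ll1+\frac{R^{2+2\eps}}T,\qquad\int_{-R}^R|J(k)|\,\nd k\ll1+\frac{R^{3/2+\eps}}{\sqrt T}.
\]
These bounds are $O(1)$ for $R=T^{1/2-\eps}$ and $R=T^{1/3-\eps}$ respectively. This completes the proof of Proposition \ref{prop: main}, and hence of Theorems \ref{thm: count} and \ref{thm: gap}.

\end{document}
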